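\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Quot}{\operatorname{Quot}}
\newcommand{\GL}{\mathrm{GL}}

\title{On the dimension of the moduli of higher rank D$0$-D$6$ states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We study the dimension of the Quot scheme of $n$ points of $\OO^{\oplus r}$ on a smooth $3$-fold when the rank $r$ may grow with $n$.
For large $r$ this amounts to the dimension of the variety of commuting triples of $n\times n$ matrices.
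We show that the latter lies between $\frac{16}{15}n^2$ and $\frac98n^2$ up to $O(n)$, that the optimal constant is detected by modules of Loewy length at most seven, and that $\frac{16}{15}$ is optimal in Loewy length three.
We also determine the leading term of the dimension, uniformly in $r$, when $n/r\to\infty$.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}
This paper asks how large the moduli spaces behind the higher rank zero dimensional Donaldson-Thomas (DT) invariants are.

Let $X$ be a smooth quasi-projective $3$-fold over $\C$.
A D$0$-D$6$ state of class $(r,n)$ is a map $\OO_X^{\oplus r}\to F$ to a sheaf of length $n$.
In the nontrivial chamber, the stable states form the quotient by $\mathrm{PGL}_r$ of an open subset of $\Quot_X(\OO_X^{\oplus r},n)$.
For Calabi-Yau $X$, their counting invariants were studied in \cite{ks,stoppa,toda}.
Nagao \cite{nagao} showed by wall-crossing that these invariants agree with those of a quiver without relations.

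The agreement does not extend to the spaces.
The quiver moduli have dimension at most $rn-r^2+1$, which would correspond to a Quot scheme of dimension $rn$.
The number
\[
Q(r,n):=\dim \Quot_X(\OO_X^{\oplus r},n)
\]
is much larger, and its determination contains two classical problems.
For $r=1$ it is the dimension of the Hilbert scheme of points.
For $r\geq n$ we have $Q(r,n)=rn+D(n)$, where
\[
D(n):=\dim\CC_n-n^2
\]
and $\CC_n$ is the variety of commuting triples of $n\times n$ matrices.

\smallskip

In \S\ref{sec_large} we treat ranks comparable with $n$.
Guralnick \cite{guralnick} and Holbrook-Omladi\v{c} \cite{ho} proved that $\CC_n$ is reducible for large $n$, using block triangular families whose excess dimension is quadratic in $n$.
The dimension of the commuting variety is known for two matrices \cite{mt} and for seven or more \cite{lns}.
See \cite{jelisiejew} for a survey of the problems for three matrices.

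Put $S=\C[x,y,z]$ and $\mm=(x,y,z)$, and regard a point of $\CC_n$ as an $S$-module.
Let $\NN_n^L\subset\CC_n$ be the set of modules killed by $\mm^L$, and set
\[
c:=\limsup_{n\to\infty}\frac{D(n)}{n^2},\qquad
c_L:=\limsup_{n\to\infty}\frac{\dim\NN_n^L-n^2}{n^2}.
\]

\begin{main}\label{thm_A}
\begin{enumerate}
\item[\textup{(1)}] For $n\geq1$ and $r\geq 4n/15$ we have
\[
\frac{n^2}{15}-2n\ \leq\ Q(r,n)-rn\ \leq\ D(n)\ \leq\ \frac{n^2}{8}+4n.
\]
\item[\textup{(2)}] We have $c_3=1/15$ and $c=c_7$.
\end{enumerate}
\end{main}

We expect that $c=1/15$, but we have not been able to prove it.
By (2), only modules of Loewy length between four and seven remain to be examined.
The upper bound rests on the following observation:
\begin{quote}
deleting a longest Jordan block of one of the three matrices lowers the excess dimension by at most about $n$, however long the block is.
\end{quote}

\smallskip

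In \S\ref{sec_any} we give an estimate valid for all ranks.

\begin{main}\label{thm_B}
For all $r,n\geq1$ we have
\[
0\ \leq\ Q(r,n)-r^{2/3}\Bigl(\frac{3n}{4}\Bigr)^{4/3}\ \leq\ (3r+2)n.
\]
\end{main}

This gives the leading term of $Q(r,n)$ whenever $n/r\to\infty$, with no restriction on the growth of $r$.
For $r=1$, the order of magnitude $n^{4/3}$ is due to Iarrobino \cite{iarrobino72} and Brian\c{c}on-Iarrobino \cite{bi}.
Tangent space estimates give the upper constants $3.64$ (\cite{rs}) and $6^{4/3}/4\approx2.73$ (a consequence of \cite{mr}).
The latter is four times the constant $(3/4)^{4/3}$ of Iarrobino's examples.
To gain this factor we degenerate $\C^3$ to the product of the surface $xy=0$ with a line, and compare modules on the surface with representations of a cyclic quiver.

\smallskip

The families used for the lower bounds are not new.
They are the module versions of those in \cite{iarrobino84,gggl}, and in low degree they are of the kind used in \cite{guralnick,ho}.
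Lemma \ref{lem_lusztig} is a case of a theorem of Lusztig \cite{lusztig}.
The passage from a Kleinian singularity to its McKay quiver is borrowed from \cite{cggs}.
Reducing to Borel-fixed points and slicing them into layers are standard devices, used for instance in \cite{bi,rs}.

\section{Ranks comparable with the length}\label{sec_large}
\subsection{Families of quotients}
\subsubsection{}
Let $\Quot_0(r,n)$ be the projective scheme of length $n$ quotients of $S^{\oplus r}$ supported at the origin, and let $Q_0(r,n)$ be its dimension.
Stratifying by the support and using \'etale coordinates on $X$, we get
\begin{equation}\label{eq_support}
Q(r,n)=\max_{n_1+\cdots+n_l=n}\ \sum_{a=1}^l\bigl(3+Q_0(r,n_a)\bigr),
\end{equation}
where all $n_a$ are positive. So we may take $X=\C^3$.
The Quot scheme is then the free quotient by $\GL_n$ of the variety of pairs formed by a point of $\CC_n$ and $r$ generators of the corresponding module.
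Hence
\begin{equation}\label{eq_frame}
Q(r,n)-rn=\dim\{F\in\CC_n\mid F\text{ is generated by $r$ elements}\}-n^2.
\end{equation}
This number is nondecreasing in $r$ and at most $D(n)$. We put $D(0)=0$.

\subsubsection{}
\begin{lem}\label{lem_family}
Let $K\geq3$ and $a,b\geq0$ be integers with $a+b\leq rK(K-1)/2$, and put $n=r(K^3-K)/6+b-a$.
Then the quotients killed by $\mm^K$ form a subset of $\Quot_0(r,n)$ of dimension at least
\[
(a+b)\Bigl(\frac{rK^2}{2}-a-b\Bigr)+\frac{rK}{2}(b-a).
\]
\end{lem}
\begin{proof}
Let $V$ and $V'$ be the parts of $S^{\oplus r}$ of degrees $K-2$ and $K-1$.
Their dimensions are $v=rK(K-1)/2$ and $v'=rK(K+1)/2$.
Consider pairs of subspaces $A\subset V$ of dimension $a$ and $B\subset V'$ of codimension $b$ with $xA+yA+zA\subset B$.
They form the zero locus of a section of a bundle of rank $3ab$ on a product of Grassmannians.

This locus is nonempty.
Indeed, let $A$ be spanned by $a$ monomials whose exponents of $z$ are as small as possible.
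If a monomial $m\in V$ is not in $A$, then $zm\notin xA+yA+zA$.
So the last space has codimension at least $v-a\geq b$.

Given such a pair and a linear map $\varphi\colon A\to V'/B$, the graph of $\varphi$, together with $B$ and $\mm^KS^{\oplus r}$, spans a submodule of colength $n$.
The submodule determines $(A,B,\varphi)$.
The family therefore has dimension at least $a(v-a)+b(v'-b)-3ab+ab$, which is the stated number.
\end{proof}

\subsection{Deleting a Jordan block}
\subsubsection{}
For commuting endomorphisms $x,y$ of an $n$-dimensional space $F$, we put
\begin{gather*}
e=\dim(\ker x\cap\ker y),\qquad e^*=\dim F/(xF+yF),\\
j=\operatorname{rank}\bigl(\ker x\cap\ker y\to F/(xF+yF)\bigr).
\end{gather*}
The kernel of the last map lies in $xF+yF$, so $e-j\leq n-e^*$, that is,
\begin{equation}\label{eq_ee}
e+e^*\leq n+j.
\end{equation}

\begin{lem}\label{lem_summand}
The triples $(x,y,z)\in\CC_n$ for which the pair $(x,y)$ has a given invariant $j$ form a set of dimension at most $n^2+D(n-j)$.
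\end{lem}
\begin{proof}
Choose a $j$-dimensional subspace of $\ker x\cap\ker y$ which meets $xF+yF$ trivially, and a complement of it which contains $xF+yF$.
This writes the $\C[x,y]$-module $M=(F,x,y)$ as $\bar M\oplus\C^j$, with $x$ and $y$ acting by zero on $\C^j$.

Let $\bar Y$ be the set of commuting pairs $\bar M$ of size $n-j$ with given values of $\bar s=\dim\End\bar M$ and $s=\dim\End(\bar M\oplus\C^j)$.
Let $Y$ be the set of pairs conjugate to some $\bar M\oplus\C^j$ with $\bar M\in\bar Y$.
The fibres of the surjection $\GL_n\times\bar Y\to Y$ have dimension at least $s+(n-j)^2-\bar s$.
Hence
\[
\dim Y+s-n^2\leq\dim\bar Y+\bar s-(n-j)^2.
\]
The triples lying over $Y$ form a set of dimension $\dim Y+s$.
Those over $\bar Y$ form a subset of $\CC_{n-j}$ of dimension $\dim\bar Y+\bar s$.
So the right side is at most $D(n-j)$, and the claim follows.
\end{proof}

\subsubsection{}
\begin{prop}\label{prop_delete}
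Let $Z\subset\CC_n$ be the set of triples in which $z$ is nilpotent of a given Jordan type, with longest block of length $\nu$. Then
\[
\dim Z-n^2\leq\max_{0\leq j\leq n-\nu}\bigl(D(n-\nu-j)+n+j\bigr).
\]
\end{prop}
\begin{proof}
Fix $z$ and write $F=\C^n=F'\oplus W$ as a $\C[z]$-module, where $W=\C[z]/(z^\nu)$.
Put $n'=n-\nu$.
If $Y$ is the variety of commuting pairs in $\End_z(F)$, then
\[
\dim Z-n^2=\dim Y-\dim\End_z(F).
\]
Since $z^\nu F'=0$, there are natural isomorphisms $\Hom_z(W,F')\simeq F'$ and $\Hom_z(F',W)\simeq F'^*$. In particular,
\[
\dim\End_z(F)=\dim\End_z(F')+2n'+\nu.
\]

By subtracting polynomials in $z$ of degree less than $\nu$ from $x$ and $y$, which accounts for $2\nu$ parameters, we may assume that
\[
x=\begin{pmatrix}x'&u_x\\v_x&0\end{pmatrix},\qquad
y=\begin{pmatrix}y'&u_y\\v_y&0\end{pmatrix}.
\]
For $t\in\C$, let $Y_t$ be the set of all such $z$-linear blocks satisfying
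\[
[x',y']+t(u_xv_y-u_yv_x)=0,\quad x'u_y-y'u_x=0,\quad v_xy'-v_yx'=0.
\]
For $t=1$ these are three of the four blocks of the equation $[x,y]=0$.
So $\dim Y\leq2\nu+\dim Y_1$.
Rescaling $(u_x,u_y)$ shows that $Y_t\simeq Y_1$ for $t\neq0$.
Each $Y_t$ is a cone, so its dimension is its local dimension at the origin, which is upper semicontinuous in $t$.
Hence $\dim Y_1\leq\dim Y_0$.

On $Y_0$ the pair $(x',y')$ commutes, and the other equations are linear in $u$ and $v$.
Let $e,e^*,j$ be the invariants of $(x',y')$.
The pairs $(u_x,u_y)$ form the kernel of a map $F'^{\oplus2}\to F'$ with image $x'F'+y'F'$.
This kernel has dimension $n'+e^*$.
Dually, the pairs $(v_x,v_y)$ form a space of dimension $n'+e$.

By Lemma \ref{lem_summand}, the commuting pairs in $\End_z(F')$ with invariant $j$ form a set of dimension at most $\dim\End_z(F')+D(n'-j)$.
Using \eqref{eq_ee} we obtain
\[
\dim Y_0\leq\dim\End_z(F')+2n'+\max_j\bigl(D(n'-j)+n'+j\bigr).
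\]
Combining these estimates gives the claim.
\end{proof}

\subsection{Modules killed by $\mm^3$}
We use the theorem of Motzkin and Taussky \cite{mt} that the variety of commuting pairs of $b\times b$ matrices has dimension $b^2+b$.

\begin{lem}\label{lem_flat}
Any $N$ entries of the commutator of two $b\times b$ matrices cut out a subvariety of codimension at least $N-b$.
\end{lem}
\begin{proof}
The subvariety is a cone.
Imposing the other $b^2-N$ entries lowers its dimension by at most $b^2-N$, and gives a variety of codimension $b^2-b$.
\end{proof}

\begin{prop}\label{prop_cube}
We have $\dim\NN_n^3\leq\frac{16}{15}n^2+n$.
\end{prop}
\begin{proof}
A triple in $\NN^3_n$ is strictly block triangular for some decomposition $\C^n=F_0\oplus F_1\oplus F_2$. Put $h_i=\dim F_i$.
The blocks $F_0\to F_2$ do not occur in the equations.
Let $G$ be the variety formed by the remaining blocks $x_i,y_i,z_i\colon F_i\to F_{i+1}$, $i=0,1$.
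Adding the dimension of the flag variety, we see that $\dim\NN^3_n-n^2$ is at most the maximum of
\begin{equation}\label{eq_Delta}
\Delta:=2h_0h_2-h_0h_1-h_1h_2+\dim G'-(h_0^2+h_1^2+h_2^2)
\end{equation}
over all $(h_0,h_1,h_2)$ and all irreducible components $G'$ of $G$.

\smallskip
\noindent\emph{Step 1: a normal form for $z$.}
On a dense open subset of $G'$, the pair $(z_0,z_1)$ lies in one orbit of $\prod_i\GL(F_i)$.
Fix a point of this orbit.
We can write
\begin{gather*}
F_0=B\oplus C\oplus E,\qquad F_1=B\oplus C\oplus C'\oplus A,\qquad F_2=B\oplus C'\oplus E',
\end{gather*}
where $z_0$ is the identity on $B\oplus C$ and kills $E$, and $z_1$ is the identity on $B\oplus C'$ and kills $C\oplus A$.
Let $\alpha,\beta,\gamma,\gamma',\varepsilon,\varepsilon'$ be the dimensions of $A,B,C,C',E,E'$.
The stabilizer of $(z_0,z_1)$ has dimension
\begin{align*}
\Sigma={}&\alpha^2+\beta^2+\gamma^2+\gamma'^2+\varepsilon^2+\varepsilon'^2\\
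&+\beta(\gamma+\gamma'+\varepsilon+\varepsilon')+\alpha(\gamma+\gamma')+\gamma\gamma'+\gamma\varepsilon+\gamma'\varepsilon'.
\end{align*}

\smallskip
\noindent\emph{Step 2: the pairs $(x,y)$.}
The component $G'$ is stable under the action of $\GL_3$ on the variables.
So at a general point we have $\operatorname{rank}(z_i+tx_i)\leq\operatorname{rank}z_i$ for all $t$, which implies $x_i(\ker z_i)\subset\operatorname{im}z_i$.
Together with $x_1z_0=z_1x_0$, this shows that $x$ is determined by the four maps
\[
x_0\colon B\oplus C\to F_1,\quad x_0\colon E\to C,\quad x_1\colon C'\to F_2,\quad x_1\colon A\to B\oplus C'.
\]
The same holds for $y$. The number of parameters for each is
\[
T=(\beta+\gamma)h_1+\varepsilon\gamma+\gamma'h_2+\alpha(\beta+\gamma').
\]

Let $\tilde x\in\End(F_1)$ have the same columns as $x_0$ on $B\oplus C$, and the same rows as $x_1$ on $B\oplus C'$.
These prescriptions agree on their overlap because $x_1z_0=z_1x_0$.
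We treat the other entries of $\tilde x$ as auxiliary free variables, and we define $\tilde y$ in the same way.
The block $B\oplus C\to B\oplus C'$ of $x_1y_0-y_1x_0$ equals the corresponding block of $[\tilde x,\tilde y]$, and it does not involve the auxiliary variables.
Lemma \ref{lem_flat} gives
\[
\dim G'-(h_0^2+h_1^2+h_2^2)\leq2T-(\beta+\gamma)(\beta+\gamma')+h_1-\Sigma.
\]

\smallskip
\noindent\emph{Step 3: a quadratic inequality.}
Put $\Gamma=\gamma+\gamma'$ and $s=\varepsilon+\varepsilon'$, so that $n=3\beta+2\Gamma+\alpha+s$.
Substituting in \eqref{eq_Delta} and expanding, we get
\[
\Delta-h_1\leq2\alpha\beta-\alpha^2+\beta\Gamma-\alpha s+\gamma\varepsilon'+\gamma'\varepsilon-(\varepsilon-\varepsilon')^2.
\]
The sum of the last three terms is
\[
\frac{\Gamma s}{2}-\frac{(\gamma-\gamma')(\varepsilon-\varepsilon')}{2}-(\varepsilon-\varepsilon')^2\leq\frac{\Gamma s}{2}+\frac{\Gamma^2}{16}.
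\]
With $u=3\beta-4\alpha$ and $v=\frac74\Gamma-s$, we have
\begin{align*}
&n^2-15\Bigl(2\alpha\beta-\alpha^2+\beta\Gamma-\alpha s+\frac{\Gamma s}{2}+\frac{\Gamma^2}{16}\Bigr)\\
&\qquad=u^2-\frac47uv+v^2+\frac{(30\beta+135\alpha)s}{7}\ \geq\ 0.
\end{align*}
Hence $\Delta\leq n^2/15+n$.
\end{proof}

\subsection{Main theorem}
\begin{prop}\label{prop_induction}
Let $L\geq2$, $\theta\geq1/(2L+2)$ and $A\geq0$.
Assume that $\dim\NN_n^L-n^2\leq\theta n^2+An$ for all $n\geq1$.
Then $D(n)\leq\theta n^2+A'n$ for all $n$, where $A'=\max\{A+3,\ \theta(L+1)+1\}$.
\end{prop}
\begin{proof}
We use induction on $n$.
A module supported at more than one point is a direct sum of nonzero modules of lengths $n_1$ and $n_2$.
Such sums form a set of dimension at most $\dim\CC_{n_1}+\dim\CC_{n_2}+2n_1n_2=n^2+D(n_1)+D(n_2)$, to which the induction hypothesis applies.

The other modules are translates of nilpotent ones.
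So it suffices to bound $3+\dim Z-n^2$ for an irreducible component $Z$ of the variety of commuting nilpotent triples.
Note that $Z$ is stable under $\GL_3$.

If $z^L=0$ on $Z$, then the $L$-th power of every linear form vanishes on $Z$.
These powers generate $\mm^L$, so $Z\subset\NN^L_n$ and the assumption applies.
Otherwise, the general $z$ has a block of length $\nu\geq L+1$.
By Proposition \ref{prop_delete}, the induction hypothesis and $A'\geq1$,
\begin{align*}
3+\dim Z-n^2&\leq\theta(n-L-1)^2+A'(n-L-1)+n+3\\
&\leq\theta n^2+A'n+\theta(L+1)^2-A'(L+1)+3\\
&\leq\theta n^2+A'n.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_A}]
Apply Lemma \ref{lem_family} with $K=3$ and $(r,a,b)=(4k,5k,4k)$.
It gives a family of quotients of length $15k$, killed by $\mm^3$, of dimension at least $75k^2$.
Forgetting the generators as in \eqref{eq_frame}, we find a subset of $\NN^3_{15k}$ of dimension at least $(15k)^2+15k^2$ whose points are generated by $4k$ elements.
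With Proposition \ref{prop_cube}, this gives $c_3=1/15$.

For general $n$, take $k=\lfloor n/15\rfloor$ and add $n-15k$ distinct reduced points, each contributing $r+2$ to the dimension of the Quot scheme.
For $r\geq4n/15$ this gives $Q(r,n)-rn\geq15k^2\geq n^2/15-2n$.

The upper bound in (1) follows from Propositions \ref{prop_cube} and \ref{prop_induction} with $(L,\theta,A)=(3,1/8,1)$.

Finally, any $\theta>c_7$ satisfies $\theta>1/15>1/16$.
So Proposition \ref{prop_induction} applies with $L=7$ and a suitable $A$, and gives $c\leq\theta$.
Since $c_7\leq c$, we get $c=c_7$.
\end{proof}

\section{Arbitrary ranks}\label{sec_any}
Throughout this section $R=S/(xy)$, and
\begin{equation}\label{eq_mu}
\mu(r,n):=r^{2/3}\Bigl(\frac{3n}{4}\Bigr)^{4/3}=\max_{\lambda\geq0}\Bigl(\lambda rn-\frac{r^2\lambda^4}{3}\Bigr).
\end{equation}

\subsection{Quivers associated to the surface $xy=0$}
\subsubsection{}
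Let $\ell\geq3$, and grade $\C[u,v]$ by $\Z/\ell$ with $\deg u=1$ and $\deg v=-1$.
For $d=(d_a)_{a\in\Z/\ell}$, let $\Lambda_d$ be the variety of graded module structures on $N=\bigoplus_a\C^{d_a}$ in which $u$ and $v$ are nilpotent.
This is Lusztig's nilpotent variety for the cyclic quiver.

\begin{lem}[\protect{\cite[\S 12]{lusztig}}]\label{lem_lusztig}
We have $\dim\Lambda_d\leq\sum_ad_ad_{a+1}$.
\end{lem}
\begin{proof}
If $N\neq0$, then by nilpotency there is an $a$ such that the image $N'_a$ of $(u,v)\colon N_{a-1}\oplus N_{a+1}\to N_a$ has codimension $t>0$.
Replacing $N_a$ by $N'_a$ gives a submodule $N'$.

The module $N$ is determined by the subspace $N'_a$, the module $N'$, and the restriction of $(v,-u)\colon N_a\to N_{a-1}\oplus N_{a+1}$ to a complement of $N'_a$.
This restriction takes values in the kernel of $(u,v)$.
So the number of parameters in addition to those of $N'$ is at most
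\[
t(d_a-t)+t(d_{a-1}+d_{a+1}-d_a+t)=t(d_{a-1}+d_{a+1}).
\]
The claim follows by induction on $\sum_a d_a$.
\end{proof}

\subsubsection{}
Let $\mathcal{R}_n\subset\CC_n$ be the variety of nilpotent triples with $xy=0$.

\begin{lem}\label{lem_surface}
We have $\dim\mathcal{R}_n\leq n^2$.
\end{lem}
\begin{proof}
Take $\ell=n+2$.
Any $M\in\mathcal{R}_n$ is a module over $R_\ell=S/(xy-z^\ell)$.
This ring is the degree zero part of $\C[u,v]$, via $(x,y,z)=(u^\ell,v^\ell,uv)$.
The induced module $N=\C[u,v]\otimes_{R_\ell}M$ is nilpotent of dimension at most $(2\ell-1)n$, and it is generated by $N_0=M$.

Let $\Lambda_d^\circ\subset\Lambda_d$ be the open set of modules generated by $N_0$.
We have shown that $\mathcal{R}_n$ is covered by the images of finitely many $\Lambda^\circ_d$, with $d_0=n$, under $N\mapsto N_0$.
The group $\prod_{a\neq0}\GL_{d_a}$ acts freely on the fibres of this map.
Hence each image has dimension at most
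\[
\sum_ad_ad_{a+1}-\sum_{a\neq0}d_a^2=n^2-\frac12\sum_a(d_a-d_{a+1})^2\leq n^2.\qedhere
\]
\end{proof}

\subsection{Degeneration}
Let $F=\bigoplus_{\alpha=1}^rS/I_\alpha$ be a point of $\Quot_0(r,n)$ with all $I_\alpha$ monomial ideals.
We associate to it the $R$-module
\[
\operatorname{gr}F:=\bigoplus_{i\geq0}(xy)^iF/(xy)^{i+1}F.
\]

\begin{prop}\label{prop_degenerate}
An irreducible component $Z$ of $\Quot_0(r,n)$ which contains $F$ satisfies
\[
\dim Z\leq rn+\dim\End_R(\operatorname{gr}F).
\]
\end{prop}
\begin{proof}
Let $\mathcal W$ be the variety of tuples $(x,y,z,w)$ of three matrices and a generating map $w\colon\C^r\to\C^n$ which represent points of $Z$.
It is irreducible of dimension $\dim Z+n^2$.
Let $\widetilde{\mathcal W}$ be the closure, in the ambient affine space, of
\[
\{(x,y,z,t,w,\epsilon)\mid(x,y,z,w)\in\mathcal W,\ \epsilon\in\C^*,\ t=xy/\epsilon\}.
\]
On $\widetilde{\mathcal W}$ the matrices $x,y,z,t$ commute, are nilpotent, and satisfy $xy=\epsilon t$.
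Every component of the fibre $\mathcal W_0$ over $\epsilon=0$ has dimension $\dim\mathcal W$.

Write $F$ in its monomial basis, and give $x^ay^bz^c$ the level $\min(a,b)$.
Conjugate by the diagonal matrix which acts as $\epsilon^i$ in level $i$.
The operators $x$ and $y$ raise the level of each monomial by $0$ or $1$, the operator $xy$ raises it by $1$, and $z$ preserves it.
The map $w$ takes values in level $0$.
So the conjugated tuple, with $t=xy/\epsilon$, has a limit in $\mathcal W_0$ as $\epsilon\to0$.
The first three matrices of the limit define $\operatorname{gr}F$.

Near this limit point, consider the projection $\mathcal W_0\to\mathcal R_n$ to $(x,y,z)$.
By semicontinuity, $t$ lies in a vector space of dimension at most $\dim\End_R(\operatorname{gr}F)$ on each fibre.
The map $w$ has $rn$ entries.
The claim now follows from Lemma \ref{lem_surface}.
\end{proof}

\subsection{Staircases}
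\subsubsection{}
The monomials of $R$ are the elements $x^sz^c$ and $y^sz^c$.
A \emph{staircase} is a finite nonempty set $L$ of such monomials which is closed under taking divisors.
Let $J_L$ be the ideal spanned by the other monomials, and put
\[
P_L=R/J_L,\qquad C(L,L')=\dim R/(J_{L'}:J_L).
\]
Since $\Hom_R(P_L,P_{L'})=(J_{L'}:J_L)/J_{L'}$, we have
\begin{equation}\label{eq_hom}
\dim\Hom_R(P_L,P_{L'})=|L'|-C(L,L').
\end{equation}
We write $L\prec L'$ if the following hold for all $s,c\geq0$:
\begin{gather*}
x^sz^c\in L\ \Rightarrow\ x^{s+1}z^{c+1}\in L',\qquad
y^sz^c\in L\ \Rightarrow\ y^{s+1}z^{c+1}\in L',\\
z^c\in L\ \Rightarrow\ z^{c+2}\in L'.
\end{gather*}
For an integer $p\geq0$ we set
\[
\sigma(p)=\sum_{0\leq j<i<p}\bigl(4(i-j)^2-1\bigr)=\frac{p^2(p^2-1)}{3}-\frac{p(p-1)}{2}.
\]

\begin{lem}\label{lem_chain}
Let $L^\rho_i$ $(0\leq i<p,\ 0\leq\rho<r)$ be staircases with $L_i^\rho\prec L^\rho_{i-1}$ for $i\geq1$. Then
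\[
\sum_{\rho,\rho'}\ \sum_{j<i}C(L_i^\rho,L_j^{\rho'})\geq r^2\sigma(p).
\]
\end{lem}
\begin{proof}
For a staircase $L$, let $a_L(c)$ and $b_L(c)$ be the least $s\geq0$ with $x^sz^c\notin L$ and with $y^sz^c\notin L$, respectively.
Put $w_L=a_L+b_L$. We use two facts.
\begin{itemize}
\item[(i)] For any $c,c_0\geq0$, at least $w_{L'}(c_0+c)-w_L(c_0)-1$ monomials with $z$-exponent $c$ lie outside $(J_{L'}:J_L)$.

Indeed, for $0\leq s<a_{L'}(c_0+c)-a_L(c_0)$, the monomial $x^sz^c$ multiplies $x^{a_L(c_0)}z^{c_0}\in J_L$ into $L'$.
The same holds with $y$ in place of $x$, and only $z^c$ can be counted twice.

\item[(ii)] If $L\prec L'$ and $L$ contains $z^c$ or $z^{c-1}$, then $w_{L'}(c+1)\geq w_L(c)+2$.

If $z^c\in L$, this follows from the first two conditions defining $\prec$.
Otherwise $w_L(c)=0$, and it follows from the third.
\end{itemize}

Write $\bar e=2p-1-e$. For $0\leq i<p$ and $i\leq e\leq\bar\imath$, put
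\[
f(i,e)=2i+\frac1r\sum_\rho w_{L^\rho_i}(e-i).
\]
As $1\in L^\rho_{p-1}$, we have $z^{2(p-1-i)}\in L_i^\rho$.
So (ii) gives $f(i-1,e)\geq f(i,e)$ whenever $i\geq1$ and the right side is defined.

Fix $j<i$ and put $d=i-j$.
Apply (i) with $(c,c_0)=(d+u,0)$ for $0\leq u\leq d$, and with $(c,c_0)=(d-u,\bar\imath-i)$ for $1\leq u\leq d$.
Summing, averaging over $\rho$ and $\rho'$, and using $f(j,i)\geq f(i,i)$ for the term $u=0$, we obtain
\begin{align*}
\frac1{r^2}\sum_{\rho,\rho'}C(L^\rho_i,L^{\rho'}_j)\geq{}&(2d+1)(2d-1)\\
&+\sum_{u=1}^d\Bigl(f(j,i+u)+f(j,\overline{i+u})-f(i,i)-f(i,\bar\imath)\Bigr).
\end{align*}
Put $g(e)=f(e,e)+f(e,\bar e)$ for $0\leq e<p$, and write $e^\flat=\min(e,\bar e)$.
Since $j\leq(i+u)^\flat$, the monotonicity of $f$ shows that each summand is at least $g((i+u)^\flat)-g(i)$.

It remains to show that these differences sum to zero over all triples $(j,i,u)$.
For given $i$ and $1\leq u\leq i$, there are $i-u+1$ choices of $j$.
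Fix $0\leq e<p$.
The number of triples with $i=e$ is $e(e+1)/2$.
The numbers of triples with $i+u=e$ and with $i+u=\bar e$ are, respectively,
\[
(e-1)+(e-3)+\cdots\qquad\text{and}\qquad e+(e-2)+\cdots,
\]
where only positive terms are taken.
These also add up to $e(e+1)/2$, so $g(e)$ cancels.
\end{proof}

\subsubsection{}
We call a monomial ideal $I$ \emph{$z$-stable} if $zm\in I$ implies $xm,ym\in I$ for every monomial $m$.

\begin{prop}\label{prop_end}
If $F=\bigoplus_{\alpha=1}^rS/I_\alpha$ has length $n$ and all $I_\alpha$ are $z$-stable, then
\[
\dim\End_R(\operatorname{gr}F)\leq\mu(r,n)+(2r-1)n.
\]
\end{prop}
\begin{proof}
Let $L_{\alpha,i}$ be the set of monomials $m$ of $R$ with $(xy)^im\notin I_\alpha$.
We keep only the nonempty sets, and denote their number by $N$.
Then $\operatorname{gr}F=\bigoplus P_{L_{\alpha,i}}$.
A monomial outside $I_\alpha$ stays outside when a factor $x$ or $y$ is replaced by $z$.
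Replacing one or both variables of a factor $xy$, we get $L_{\alpha,i}\prec L_{\alpha,i-1}$ for $i\geq1$.

For any two staircases there is an exact sequence
\[
0\to P_{L\cup L'}\to P_L\oplus P_{L'}\to P_{L\cap L'}\to0.
\]
By left exactness of $\Hom$, replacing two summands $P_L,P_{L'}$ by $P_{L\cup L'},P_{L\cap L'}$ does not decrease the dimension of the endomorphism algebra.
If $L$ and $L'$ are not nested, the replacement increases $\sum|L|^2$.
So after finitely many steps we reach the nested family $\tilde L_0\supset\cdots\supset\tilde L_{N-1}$, where $\tilde L_l$ consists of the monomials lying in more than $l$ of the $L_{\alpha,i}$.

A monomial of $\tilde L_{l+r}$ lies in more than $l$ of the $L_{\alpha,i}$ with $i\geq1$.
Hence $\tilde L_{l+r}\prec\tilde L_l$.
Put $p=\lfloor N/r\rfloor$, and apply Lemma \ref{lem_chain} to $L^\rho_i=\tilde L_{ri+\rho}$.
By \eqref{eq_hom},
\[
\dim\End_R(\operatorname{gr}F)\leq Nn-r^2\sigma(p)\leq(r-1)n+prn-r^2\sigma(p).
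\]
This proves the claim for $p=0$.
For $p\geq1$ we have $3\sigma(p)=p(p-1)(p^2+p-\frac32)\geq(p-1)^4$, and we conclude by \eqref{eq_mu} with $\lambda=p-1$.
\end{proof}

\subsection{The uniform estimate}
\begin{proof}[Proof of Theorem \ref{thm_B}]
\emph{Upper bound.}
Each irreducible component of $\Quot_0(r,n)$ is projective and stable under $\GL_3\times\GL_r$.
Choose a Borel subgroup containing the diagonal torus and the substitutions $z\mapsto z+tx$ and $z\mapsto z+ty$.
By Borel's theorem, the component contains a fixed point of this subgroup.

Invariance under the torus forces the fixed point to have the form $\bigoplus_\alpha S/I_\alpha$ with $I_\alpha$ monomial.
Each $I_\alpha$ is preserved by $x\partial_z$ and $y\partial_z$, so it is $z$-stable.
Propositions \ref{prop_degenerate} and \ref{prop_end} give
\[
Q_0(r,n)\leq\mu(r,n)+(3r-1)n.
\]
Since $\mu(r,n)$ is superadditive in $n$, Equation \eqref{eq_support} gives $Q(r,n)\leq\mu(r,n)+(3r+2)n$.

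\smallskip
\noindent\emph{Lower bound.}
If $n\leq2r$, then $\mu(r,n)\leq rn\leq Q(r,n)$.
Assume that $n>2r$.
The intervals with centres $(K^3-K)/6$ and radii $K^2/4$, for $K\geq3$, cover $[2,\infty)$.
So there is a $K\geq3$ such that
\[
\delta:=n-\frac{r(K^3-K)}{6}\quad\text{satisfies}\quad|\delta|\leq\frac{rK^2}{4}.
\]
Let $t\in\delta+2\Z$ be nearest to $rK^2/4$.
Then $|t-rK^2/4|\leq1$ and $|\delta|\leq t\leq rK(K-1)/2$.
We apply Lemma \ref{lem_family} with $a+b=t$ and $b-a=\delta$.
Writing $6n=rK^3(1+\xi)$, we get
\[
Q_0(r,n)+1\geq\frac{r^2K^4}{16}+\frac{rK\delta}{2}=\frac{r^2K^4}{16}\Bigl(1+\frac{4\xi}{3}+\frac{4}{3K^2}\Bigr).
\]
Here $|\xi|\leq\frac{3}{2K}+\frac1{K^2}\leq\frac2K$.
So the last bracket is at least $(1+\xi)(1+\xi/3)\geq(1+\xi)^{4/3}$.
Since $\mu(r,n)=r^2K^4(1+\xi)^{4/3}/16$, we obtain $Q(r,n)\geq3+Q_0(r,n)\geq\mu(r,n)$.
\end{proof}

\begin{rem}
\textup{When $r$ is proportional to $n$, the error term in Theorem \ref{thm_B} has the same order as the main term, and neither of our theorems gives the exact constant.
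Lemma \ref{lem_family} suggests that, for $n\geq2r$,
\[
Q(r,n)=rn+\max_{K\geq3,\ 0\leq g\leq r}\Bigl(\frac{K-2}{2}\,gn-\frac{K^2(K^2-4)}{48}\,g^2\Bigr)+O(n).
\]
For $r\geq4n/15$ the maximum is $n^2/15$, attained at $K=3$ and $g=4n/15$. We leave this formula as a conjecture.}
\end{rem}

\end{document}
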